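\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Et}{\widetilde{\mathbf{E}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\wh}{\widehat}

\begin{document}
\title{A non-asymptotic Pinsker theorem\\ and adaptive estimation with optimal remainder\\ in heteroscedastic nonparametric regression}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Pinsker's theorem states that linear estimators are asymptotically minimax over ellipsoids. We prove a finite-sample form of it. In every Gaussian linear model, with fixed or random design, the minimax quadratic risk over an ellipsoid lies between the expected trace of a posterior covariance matrix and the same quantity with the seven largest eigenvalues removed. In white noise, therefore, no estimator improves on the best linear one by more than seven times the noise variance, whatever the ellipsoid. The lower bound holds in any regular model with bounded Fisher information. For heteroscedastic regression we deduce that the Pinsker bound is exact up to $O(1/n)$, and we attain this accuracy adaptively. We show that the order $1/n$ cannot be improved.
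\footnote{{\sl AMS Subject Classification}: primary 62C20; secondary 62G08, 62J05.}
\footnote{{\sl Key words}: adaptive estimation, ellipsoid, heteroscedastic regression, minimax risk, Pinsker's theorem, van Trees inequality.}
\end{abstract}

\section{Introduction}

We study the estimation of a function $S$ from the heteroscedastic observations
\begin{equation}\label{model}
y_j=S(x_j)+\sigma_j(S)\,\xi_j,\qquad x_j=j/n,\quad 1\le j\le n .
\end{equation}
The $\xi_j$ are independent, centered and of unit variance. Their laws are unknown, and so are the scale coefficients, which may depend on $S$. An example used in econometrics is
\begin{equation}\label{example}
\sigma_j^2(S)=c_0+c_1x_j+c_2S^2(x_j)+c_3\int_0^1S^2(t)\,dt ,\qquad c_i>0 .
\end{equation}

Over a Sobolev ball the minimax quadratic risk is known up to a factor $1+o(1)$. This is due to Nussbaum, 1985, for constant variance, to Efromovich, Pinsker, 1996, for variances depending on $x_j$, and to Galtchouk, Pergamenshchikov, 2010, for variances such as \eqref{example}. All these results descend from the theorem of Pinsker, 1980: the minimax risk $\cR^*$ over an ellipsoid is asymptotically equivalent to the minimax risk $\cR^L$ of linear estimators. One can compute $\cR^L$ for each sample size, but not $\cR^*$. What the theory says for a given $n$ thus depends on one question: how large can $\cR^L-\cR^*$ be?

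Two kinds of answers are available. The first bounds the ratio by a constant. Donoho, Liu, MacGibbon, 1990, prove $\cR^L\le1.25\,\cR^*$ in the sequence model. Juditsky, Nemirovski, 2018, obtain larger factors for general observation matrices and more general sets. For random designs, Pathak, Wainwright, Xiao, 2023, prove $\cR^L\le4\cR^*$, with a refinement that is asymptotically exact in some regimes. The second kind follows the errors in Pinsker's proof; see Belitser, Levit, 1995, and Allard, 2025. For a Sobolev ellipsoid with $N$ effective coordinates and noise variance $\epsilon^2$, the risk is of order $\epsilon^2N$, and Allard's Theorem~5 gives $\cR^L-\cR^*=O(\epsilon^2\sqrt{N\ln N})$. This is the best such bound known to us. The factor $\sqrt N$ is inherent in the method. The least favorable Gaussian prior satisfies the constraint only on average, and it must be shrunk by a relative amount $N^{-1/2}$ to fit inside the ellipsoid.

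The goal of this paper is to show that the true loss is at most seven coordinates. For every ellipsoid and every noise level in the white noise model,
\begin{equation}\label{headline}
\cR^L-7\epsilon^2\le\cR^*\le\cR^L .
\end{equation}
The general form of \eqref{headline} allows any design, fixed or random, any noise covariance and any quadratic loss, and its lower half does not require Gaussian observations. For the model \eqref{model} it yields the minimax risk up to $O(1/n)$, and we give an adaptive procedure with the same accuracy. Conversely, nonlinear estimators do gain an amount of order $1/n$, and adaptation does cost an amount of this order.

Instead of shrinking the Gaussian prior, we condition it to lie near one level surface of the constraint, chosen at the mode of the constraint's distribution. We then apply the van Trees inequality with matrix weights (Gill, Levit, 1995), taking weights tangent to this surface. At the mode, the terms that depend on the dimension cancel exactly. Priors on the boundary are classical for Euclidean balls (see Marchand, 1993, and Dicker, 2016), where one can use rotation invariance. No symmetry is needed here.

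Section~\ref{sec:proc} defines the adaptive procedure, Section~\ref{sec:cond} lists the conditions, and Section~\ref{sec:main} states the results. Sections~\ref{sec:up} and~\ref{sec:low} give the main steps for the upper and lower bounds. Arbitrary designs and non-periodic functions are treated in Section~\ref{sec:np}. Section~\ref{sec:concl} concludes, and Section~\ref{sec:proofs} contains the remaining proofs.

\section{Adaptive procedure}\label{sec:proc}

Let $n\ge3$ be odd. Put $(u,v)_n=n^{-1}\sum_l u(x_l)v(x_l)$ and $\|u\|_n^2=(u,u)_n$, with the same notation for vectors such as $y=(y_1,\dots,y_n)'$. A prime denotes transposition and $|\cdot|$ the Euclidean norm. Let
$$
\phi_1=1,\qquad \phi_{2\nu}(x)=\sqrt2\cos(2\pi\nu x),\qquad \phi_{2\nu+1}(x)=\sqrt2\sin(2\pi\nu x),
$$
and let $\nu_j=[j/2]$ be the frequency of $\phi_j$. The functions $\phi_1,\dots,\phi_n$ are orthonormal for $(\cdot,\cdot)_n$. Write $\theta_{j,n}=(S,\phi_j)_n$ and $\wh\theta_{j,n}=(y,\phi_j)_n$.

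For each pair of integers $\alpha=(\beta,l)$ with $1\le\beta\le n$ and $1\le l\le\sqrt{n/2}$, define the Pinsker filter
$$
\wh S_\alpha=\sum_{j=1}^n\lambda_\alpha(j)\,\wh\theta_{j,n}\,\phi_j,\qquad
\lambda_\alpha(j)=\bigl(1-(\nu_j/l^2)^\beta\bigr)_+ .
$$
Since $\cos^2+\sin^2=1$, the variance of $\wh S_\alpha$ depends on the scale coefficients only through
$$
\varsigma_n(S)=\frac1n\sum_{j=1}^n\sigma_j^2(S).
$$
We estimate this quantity by $\wh\varsigma_n=(2n)^{-1}\sum_{j=1}^n(y_j-y_{j-1})^2$, where $y_0=y_n$.

For a probability vector $w=(w_\alpha)$ let $\wh S_w=\sum_\alpha w_\alpha\wh S_\alpha$, and consider the convex cost function
$$
\Psi_n(w)=\frac12\|y-\wh S_w\|_n^2+\sum_\alpha w_\alpha\Bigl(\frac12\|y-\wh S_\alpha\|_n^2+\frac{2\wh\varsigma_n\sum_j\lambda_\alpha(j)+\beta^3}{n}\Bigr).
$$
Our estimator is $\wh S_*=\wh S_{\wh w}$, where $\wh w$ minimizes $\Psi_n$. By strict convexity in $\wh S_w$, it does not depend on the choice of the minimizer.

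\begin{remark}
This is the $Q$-aggregation method of Dai, Rigollet, Zhang, 2012, in the form given to it for linear estimators by Bellec, 2018. Bellec, Yang, 2019, showed that for ordered smoothers in Gaussian noise of known constant variance it loses only $O(1/n)$ against the best smoother. The grid of squares $l^2$ lets us obtain such a bound in the model \eqref{model} by a union bound.
\end{remark}

\section{Conditions}\label{sec:cond}

Let $\|\cdot\|$ be the norm of $L_2[0,1]$. For an integer $k\ge1$ and $r>0$, let $W^k_r$ be the set of $1$-periodic functions $S$ with $S^{(k-1)}$ absolutely continuous and $\sum_{i=0}^k\|S^{(i)}\|^2\le r$. Put $a(\nu)=\sum_{i=0}^k(2\pi\nu)^{2i}$. The discrete complex Fourier coefficient of $S$ at frequency $\nu$ is the sum of the ordinary ones at the frequencies $\nu+mn$, $m\in\mathbb Z$. By the Cauchy--Schwarz inequality and its case of equality, the vectors $(\theta_{j,n})_{j\le n}$ with $S\in W^k_r$ therefore fill the ellipsoid
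\begin{equation}\label{alias}
\sum_{j=1}^na_{j,n}\theta_{j,n}^2\le r,\qquad \frac1{a_{j,n}}=\sum_{m\in\mathbb Z}\frac1{a(\nu_j+mn)} .
\end{equation}
In particular $a_{j,n}\asymp(1+\nu_j)^{2k}$, and $1/a_{j,n}\le(2\pi\nu_j)^{-2k}+Cn^{-2k}$ for $j\ge2$.

We use the following conditions on the scale coefficients.
\begin{itemize}
\item[$\mathbf H_1)$] $\sigma_j(S)=g(x_j,S)$, where $g>0$ and $0<g_*\le g^2(x,S)\le g^*$ for all $x\in[0,1]$ and $S\in W^k_r$.
\item[$\mathbf H_2)$] For each $x$, the map $g^2(x,\cdot)$ is continuously Fr\'echet differentiable on $C[0,1]$. For $S\in W^k_r$ its derivative satisfies
$$|L_{x,S}(h)|\le C^*\|S\|_\infty\bigl(|h(x)|+\|h\|\bigr).$$
\item[$\mathbf H_3)$] The function $g_0=g(\cdot,0)$ belongs to $C^k[0,1]$.
\end{itemize}
Fix $l^*\ge105$. Let $\mathcal P_n$ be the family of laws of independent centered variables $\xi_1,\dots,\xi_n$ with $\E\xi_j^2=1$ and $\E\xi_j^8\le l^*$. It contains the standard Gaussian law $q$.

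\begin{remark}
The example \eqref{example} satisfies $\mathbf H_1)$--$\mathbf H_3)$ for all $k$ and $r$. Our smoothness and moment conditions are stronger than those of Galtchouk, Pergamenshchikov, 2010, who need only a continuous $g_0$ and four moments for their first-order result. Conditions $\mathbf H_2)$ and $\mathbf H_3)$ are used only in the lower bound.
\end{remark}

Finally, we call a parametric model with densities $p_\theta$, $\theta\in\Theta\subset\R^d$, {\em regular} if $\theta\mapsto\sqrt{p_\theta}$ is continuously differentiable from the interior of $\Theta$ into $L_2$. Its Fisher information matrix is denoted by $\mathcal I(\theta)$.

\section{Main results}\label{sec:main}

We begin with general ellipsoids. Let $Q\succ0$ and $H\succeq0$ be $d\times d$ matrices, and put
$$
\Theta=\{\theta\in\R^d:\theta'Q\theta\le1\},\qquad
\cR^*=\inf_{\wh\theta}\sup_{\theta\in\Theta}\E_\theta\,(\wh\theta-\theta)'H(\wh\theta-\theta).
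$$
For $\Gamma,J\succeq0$ let
$$
K(\Gamma,J)=\Gamma^{1/2}\bigl(I+\Gamma^{1/2}J\Gamma^{1/2}\bigr)^{-1}\Gamma^{1/2}.
$$
This is the posterior covariance for the prior $\mathcal N(0,\Gamma)$ in a Gaussian shift model with information $J$. Let $\kappa_1(\Gamma,J)\ge\kappa_2(\Gamma,J)\ge\dots$ be the eigenvalues of $H^{1/2}K(\Gamma,J)H^{1/2}$, continued by zeros. Their sum is the Bayes risk in that model.

\begin{theorem}\label{th:regular}
Suppose that the model is regular and that $\mathcal I(\theta)\preceq J$ in the interior of $\Theta$. Then for every $\Gamma\succeq0$ with $\tr Q\Gamma\le1$,
$$
\cR^*\ge\sum_{i\ge8}\kappa_i(\Gamma,J).
$$
\end{theorem}

Now suppose that we observe $(X,Y)$, where
\begin{equation}\label{linear}
Y=X\theta+\xi,\qquad\xi\sim\mathcal N(0,I).
\end{equation}
Here $X$ is a random matrix, independent of $\xi$, with an arbitrary law not depending on $\theta$. Any known nonsingular noise covariance reduces to this case. Let $\cR^L$ be the minimax risk of the estimators $A(X)Y$. Let $\Gamma_*$ maximize $\E\tr HK(\Gamma,X'X)$ over all $\Gamma\succeq0$ with $\tr Q\Gamma\le1$.

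\begin{theorem}\label{th:linear}
In the model \eqref{linear}, with $\kappa_i=\kappa_i(\Gamma_*,X'X)$,
$$
\E\sum_{i\ge8}\kappa_i\ \le\ \cR^*\ \le\ \cR^L=\E\sum_{i\ge1}\kappa_i .
$$
In particular $0\le\cR^L-\cR^*\le7\,\E\kappa_1$.
\end{theorem}

\begin{remark}
The upper bound is known (Pathak, Wainwright, Xiao, 2023, Theorem~1). The lower bound replaces their factor $1/4$ by $1-7/N$, where $N=\cR^L/\E\kappa_1$ is the effective dimension. So $\cR^*\sim\cR^L$ along every sequence of designs, ellipsoids and losses for which $N\to\infty$.
\end{remark}

\begin{remark}
In Pinsker's setting $y_j=\theta_j+\epsilon_j\xi_j$, $\sum a_j^2\theta_j^2\le1$, $0<a_j\to\infty$, his formula reads $\cR^L=\sum\epsilon_j^2(1-\mu a_j)_+$, where $\mu>0$ solves $\sum\epsilon_j^2a_j(1-\mu a_j)_+=\mu$. Apply Theorem~\ref{th:regular} to the finitely many coordinates with $\mu a_j<1$, taking $\Gamma=\diag\bigl(\epsilon_j^2((\mu a_j)^{-1}-1)\bigr)$. It shows that $\cR^*$ is at least Pinsker's sum with its seven largest terms deleted. This gives \eqref{headline}.
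\end{remark}

We return to the model \eqref{model}. Define the robust risk and the Pinsker bound by
\begin{align*}
\cR_n(\wh S,S)&=\sup_{p\in\mathcal P_n}\E_{S,p}\|\wh S-S\|_n^2,\\
\gamma_n(S)&=\bigl((2k+1)r\bigr)^{1/(2k+1)}\Bigl(\frac{k\,\varsigma_n(S)}{\pi(k+1)\,n}\Bigr)^{2k/(2k+1)} .
\end{align*}
Below, $C$ and $c$ are positive constants depending only on $k$, $r$, $l^*$, the constants in the conditions assumed and, under $\mathbf H_3)$, the $C^k$ norm of $g_0$. The next three theorems hold for all odd $n\ge C$.

\begin{theorem}\label{th:upper}
Let $k\ge1$ and $r>0$ be arbitrary, and assume $\mathbf H_1)$. Then
$$
\sup_{S\in W^k_r}\bigl(\cR_n(\wh S_*,S)-\gamma_n(S)\bigr)\le\frac Cn .
$$
\end{theorem}

\begin{theorem}\label{th:lower}
Assume $\mathbf H_1)$--$\mathbf H_3)$. Then
$$
\inf_{\wh S}\sup_{S\in W^k_r}\bigl(\E_{S,q}\|\wh S-S\|_n^2-\gamma_n(S)\bigr)\ge-\frac Cn ,
$$
where the infimum is over all estimators, including those that use $k$, $r$ and $g$.
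\end{theorem}

For example, if the scale does not depend on $S$, the maximal risk of $\wh S_*$ exceeds the exact minimax risk by at most $C/n$. This is the order of the cost of estimating one real parameter. The last theorem shows that both orders obtained above are exact.

\begin{theorem}\label{th:sharp}
Let $\sigma_j\equiv1$ and let the noise be Gaussian. Denote by $\cR^*_n(r)$ and $\cR^L_n(r)$ the minimax and the linear minimax risks over $W^k_r$ for the loss $\|\wh S-S\|_n^2$. Then
\begin{equation}\label{gap}
\frac cn\le\cR^L_n(r)-\cR^*_n(r)\le\frac7n
\end{equation}
and
\begin{equation}\label{price}
\inf_{\wh S}\ \sup_{r/2\le\rho\le2r}\Bigl(\sup_{S\in W^k_\rho}\E_{S,q}\|\wh S-S\|_n^2-\cR_n^*(\rho)\Bigr)\ge\frac cn .
\end{equation}
\end{theorem}

\section{Upper bound}\label{sec:up}

Theorem~\ref{th:upper} follows from an oracle inequality with leading constant one, proved in Section~\ref{ss:oracle}.

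\begin{theorem}\label{th:oracle}
Under $\mathbf H_1)$, for all $S\in W^k_r$,
$$
\cR_n(\wh S_*,S)\le\min_{\alpha=(\beta,l)}\Bigl(\cR_n(\wh S_\alpha,S)+\frac{\beta^3}n\Bigr)+\frac Cn .
$$
\end{theorem}

Take $\alpha=(k,l)$ and write $\omega=l^2$. By \eqref{alias}, the squared bias of $\wh S_\alpha$ is at most
$$
r\max_j\frac{(1-\lambda_\alpha(j))^2}{a_{j,n}}\le r(2\pi\omega)^{-2k}+Cn^{-2k}.
$$
Its variance equals $n^{-1}\varsigma_n(S)\sum_j\lambda_\alpha^2(j)$, and $\sum_j\lambda^2_\alpha(j)\le1+2\omega\int_0^1(1-t^k)^2dt$. Hence $\cR_n(\wh S_\alpha,S)\le U(\omega)+C/n$, where
$$
U(\omega)=r(2\pi\omega)^{-2k}+\frac{4k^2}{(k+1)(2k+1)}\,\frac{\varsigma_n(S)\,\omega}n .
$$
The function $U$ is minimal at the point $\omega_*=\omega_*(S)$ given by
\begin{equation}\label{omega}
\omega_*^{2k+1}=\frac{(k+1)(2k+1)\,r\,n}{2k\,(2\pi)^{2k}\,\varsigma_n(S)},\qquad
U(\omega_*)=\frac{2k}{k+1}\,\frac{\varsigma_n(S)\,\omega_*}n=\gamma_n(S).
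\end{equation}
On $[\omega_*/2,2\omega_*]$ its second derivative is at most $C/(n\omega_*)$. Some admissible $l$ satisfies $|l^2-\omega_*|\le C\sqrt{\omega_*}$, and then $U(l^2)\le\gamma_n(S)+C/n$. Together with Theorem~\ref{th:oracle}, this proves Theorem~\ref{th:upper}.

\section{Lower bound}\label{sec:low}

\subsection{Lower bound for regular parametric models}

The central result of the paper is the existence of one prior on the ellipsoid that can replace the Gaussian prior in all models and for all quadratic losses.

\begin{theorem}\label{th:prior}
Let $\Gamma\succ0$ and $\tr Q\Gamma<1$. There is a probability measure $\pi$ on the interior of $\Theta$, depending only on $Q$ and $\Gamma$, with $\int\theta\theta'\,d\pi\preceq\Gamma$ and the following property. Let $H,J\succeq0$, and let a regular model satisfy $\mathcal I(\theta)\preceq(1+\delta(\theta))J$ for a bounded measurable $\delta\ge0$. Then every estimator satisfies
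$$
\int\E_\theta\,(\wh\theta-\theta)'H(\wh\theta-\theta)\,d\pi
\ge\sum_{i\ge8}\kappa_i(\Gamma,J)-\int\delta\,d\pi\,\sum_{i\ge1}\kappa_i(\Gamma,J).
$$
\end{theorem}

The proof is in Section~\ref{ss:prior}. Theorem~\ref{th:regular} follows on taking $\delta=0$, because the $\kappa_i$ are continuous in $\Gamma$. We shall also need to impose linear constraints on a Gaussian prior.

\begin{lemma}\label{le:restrict}
Let $\Gamma\succ0$, let $E\subset\R^d$ be a subspace of codimension $p$, and let $\Gamma_E$ be the covariance of $\mathcal N(0,\Gamma)$ conditioned on $E$. Then $\Gamma_E\preceq\Gamma$ and
$$\kappa_{i+p}(\Gamma,J)\le\kappa_i(\Gamma_E,J)\le\kappa_i(\Gamma,J).$$
\end{lemma}

\begin{proof}
The matrix $K(\Gamma,J)$ is the conditional covariance of $\theta\sim\mathcal N(0,\Gamma)$ given $J^{1/2}\theta+\xi$. One obtains $K(\Gamma_E,J)$ by conditioning in addition on $p$ linear forms of $\theta$. This subtracts a nonnegative matrix of rank at most $p$, so Weyl's inequalities apply. The case $J=0$ gives $\Gamma_E\preceq\Gamma$.
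\end{proof}

\subsection{Parametric family of regression functions}

We now prove Theorem~\ref{th:lower}. Let $\omega_*=\omega_*(0)\asymp n^{1/(2k+1)}$ be given by \eqref{omega}, and let $\omega\in[\omega_*/2,\omega_*]$. For $\theta=(\theta_j)_{1\le\nu_j<\omega}$ put
$$
f_\theta=\sum_j\theta_j\phi_j,\qquad S_\theta=g_0f_\theta\quad\text{on }[0,1].
$$
Define $Q$, $H$, $J$ and $\Gamma$ by
$$
\theta'Q\theta=\frac1r\sum_{i=0}^k\|S_\theta^{(i)}\|^2,\qquad\theta'H\theta=\|S_\theta\|_n^2,\qquad J=nI,\qquad
\Gamma=\frac1n\diag\bigl((\omega/\nu_j)^k-1\bigr).
$$

For $\theta\sim\mathcal N(0,\Gamma)$ the process $f_\theta$ is stationary. The moment $\E f_\theta^{(a)}(x)f_\theta^{(b)}(x)$ vanishes when $a+b$ is odd. Otherwise its modulus is $m_{a+b}$, where $m_i=\sum_j\Gamma_{jj}(2\pi\nu_j)^i$. Comparing sums with integrals, we find
$$
m_{2k}=\frac{2k(2\pi)^{2k}}{(k+1)(2k+1)}\,\frac{\omega^{2k+1}}n+O\Bigl(\frac{\omega^{2k}}n\Bigr),\qquad
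m_{2i}=O\Bigl(\frac{\omega^{2k}}n\Bigr)\quad(i<k).
$$
Also $\|g_0\|^2=\varsigma_n(0)+O(1/n)$. Leibniz's rule and $\mathbf H_3)$ therefore give
$$
\tr Q\Gamma=(\omega/\omega_*)^{2k+1}+O(1/\omega).
$$
We take $\omega=\omega_*-C_1$, with a constant $C_1$ large enough to ensure $\tr Q\Gamma<1$.

Here $K(\Gamma,J)=n^{-1}\diag(1-(\nu_j/\omega)^k)$. Using $\cos^2+\sin^2=1$ and \eqref{omega}, we obtain
\begin{equation}\label{trace}
\sum_{i\ge1}\kappa_i(\Gamma,J)=\varsigma_n(0)\tr K(\Gamma,J)=\gamma_n(0)+O(1/n),\qquad\kappa_1(\Gamma,J)\le\frac{g^*}n .
\end{equation}

Since $g_0$ need not be periodic, we restrict $\theta$ to the subspace $E$ defined by $f_\theta^{(i)}(0)=0$, $0\le i\le k$. Its codimension is at most $k+1$. For $\theta\in E\cap\Theta$, the periodic extension of $S_\theta$ belongs to $W^k_r$.

\subsection{Bayes risk}

Integrating the bound in $\mathbf H_2)$ along the segment from $0$ to $S$ gives
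\begin{equation}\label{scale}
|g^2(x,S)-g_0^2(x)|\le C\|S\|_\infty^2,\qquad S\in W^k_r .
\end{equation}
With Gaussian noise, the model \eqref{model} with $S=S_\theta$, $\theta\in E\cap\Theta$, is regular. For $h\in E$, by \eqref{scale} and $\mathbf H_2)$,
$$
h'\mathcal I(\theta)h=\sum_{j=1}^n\frac{S_h^2(x_j)}{g^2(x_j,S_\theta)}+\frac12\sum_{j=1}^n\frac{L_{x_j,S_\theta}(S_h)^2}{g^4(x_j,S_\theta)}
\le\bigl(1+C\|S_\theta\|_\infty^2\bigr)\,n|h|^2 .
$$
Let $\pi$ be the prior of Theorem~\ref{th:prior} on the space $E$ for the covariance $\Gamma_E$. Since $\int\theta_j^2\,d\pi\le\Gamma_{jj}$, Minkowski's inequality gives
$$
\int\|S_\theta\|_\infty^2\,d\pi\le2g^*\Bigl(\sum_j\Gamma_{jj}^{1/2}\Bigr)^2
\le\frac{C\omega^k}n\Bigl(\sum_{1\le\nu<\omega}\nu^{-1/2}\Bigr)^2\le\frac{C\omega^{k+1}}n\le\frac C\omega .
$$
Projecting an estimator onto $\{S_\theta:\theta\in E\}$ in the norm $\|\cdot\|_n$ does not increase its loss. Recall that $\gamma_n(0)\asymp\omega/n$. Theorem~\ref{th:prior}, Lemma~\ref{le:restrict} and \eqref{trace} now yield, for every $\wh S$,
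$$
\int\E_{S_\theta,q}\|\wh S-S_\theta\|_n^2\,d\pi
\ge\Bigl(1-\frac C\omega\Bigr)\sum_{i\ge1}\kappa_i(\Gamma,J)-\frac{(k+8)g^*}n\ge\gamma_n(0)-\frac Cn .
$$
On the other hand, \eqref{scale} gives $\int\gamma_n(S_\theta)\,d\pi\le(1+C/\omega)\gamma_n(0)\le\gamma_n(0)+C/n$. Subtracting the two bounds proves Theorem~\ref{th:lower}.

\section{Arbitrary designs and non-periodic functions}\label{sec:np}

Periodicity, the regular design and the smoothness of $g_0$ served to put the risk in closed form. The comparison with linear estimators needs none of them.

\begin{prop}\label{pr:design}
Let $W$ be a closed centered ball in a Hilbert space of functions with continuous point evaluations, for instance a non-periodic Sobolev ball on $[0,1]$. Let $y_j=S(x_j)+\sigma_j\xi_j$, with arbitrary points $x_j$, known $\sigma_j>0$ and standard Gaussian noise. For every $n$, the minimax risks over $W$ for the loss $\|\wh S-S\|_n^2$ satisfy
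$$
\cR^L-\frac7n\max_j\sigma_j^2\le\cR^*\le\cR^L .
$$
\end{prop}

\begin{proof}
The vectors $(S(x_j))_{j\le n}$ with $S\in W$ form a set $\{B\theta:|\theta|\le1\}$ for some matrix $B$. Estimators may be projected onto the range of $B$. Put $\Sigma=\diag(\sigma_j^2)$ and apply Theorem~\ref{th:linear} with $X=\Sigma^{-1/2}B$ and $H=B'B/n$. The posterior covariance of $B\theta$ is at most the error covariance $\Sigma$ of the estimator $y$. Thus $\kappa_1\le\max_j\sigma_j^2/n$.
\end{proof}

The risk of a linear estimator depends only on the first two moments of the noise. The same bounds therefore hold for the robust risk.

\section{Conclusion}\label{sec:concl}

Pinsker's theorem holds in every finite sample, with an error of at most seven coordinates. In heteroscedastic regression, one procedure that knows neither the smoothness, the radius, the scale nor the noise law attains the Pinsker bound up to $O(1/n)$. We have not determined the best constant in place of seven, nor the exact coefficients of $1/n$ in \eqref{gap} and \eqref{price}.

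\section{Proofs}\label{sec:proofs}

\subsection{Properties of Gaussian quadratic forms}

Throughout, $\zeta$ is a standard Gaussian vector and $p_m$ is the chi-square density with $m$ degrees of freedom.

\begin{lemma}\label{le:bias}
Let $h\sim\mathcal N(0,\Sigma)$ with $\Sigma\succ0$, let $D,W\succeq0$, and let $\chi\ge0$ be bounded and measurable. Then
$$
\E\bigl[h'Wh\,\chi(h'Dh)\bigr]\le\tr(W\Sigma)\,\sup_{x\in\R}\E\chi(h'Dh+x).
$$
\end{lemma}

\begin{proof}
By a linear change of variables we may take $h=\zeta$ and $D=\diag(d_j)$. Off-diagonal terms vanish by symmetry. Since $xp_1(x)=p_3(x)$, we have $\E[\zeta_j^2\chi(\zeta'D\zeta)]=\E\chi(\zeta'D\zeta+d_jV)$, where $V$ is independent of $\zeta$ and has density $p_2$.
\end{proof}

\begin{lemma}\label{le:decomp}
Suppose that $\sum d_j\zeta_j^2$ has a density bounded by $f^*$, and that $\tilde d_j\ge\varrho d_j>0$ for all $j$, where $\varrho>0$. Then $\sum\tilde d_j\zeta_j^2$ has a density bounded by $f^*/\varrho$.
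\end{lemma}

\begin{proof}
We use the classical self-decomposability of the gamma law. For $0<a\le b$,
$$
\Bigl(\frac{1+2as}{1+2bs}\Bigr)^{1/2}=\exp\Bigl(-\int_0^\infty(1-e^{-sx})\,\frac{e^{-x/(2b)}-e^{-x/(2a)}}{2x}\,dx\Bigr)
$$
is the Laplace transform of a compound Poisson law. So $b\zeta_1^2$ is distributed as $a\zeta_1^2$ plus an independent variable. Consequently $\sum\tilde d_j\zeta_j^2$ is distributed as $\varrho\sum d_j\zeta_j^2$ plus an independent variable.
\end{proof}

\subsection{Proof of Theorem~\ref{th:prior}}\label{ss:prior}

For $d\le7$ the point mass at zero will do, so let $d\ge8$.

\medskip\noindent{\bf Step 1: the prior.}
Write $\Gamma=MM'$ with $M'QM=\diag(q_1,\dots,q_d)$ and $q_1\ge\dots\ge q_d>0$. Let $M_0$ be $M$ with its first four columns replaced by zeros. Put
$$
D=\diag(1,1,1,1,q_5/q_4,\dots,q_d/q_4),\qquad T=\zeta'D\zeta,\qquad\theta=M_0\zeta .
$$
Then $0\prec D\preceq I$, $\theta'Q\theta\le q_4T$ and $q_4\tr D\le\tr Q\Gamma<1$. The coordinates $w=(\zeta_1,\dots,\zeta_4)$ do not enter $\theta$. They serve to smooth the law of $T$.

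The density $f$ of $T$ is a convolution with $p_4$. It is therefore bounded, continuous and zero on $(-\infty,0]$. Fix a smooth probability density $V$ supported in $[-1,1]$. For $\varepsilon>0$ let
$$
\chi(s)=\varepsilon^{-1}V\bigl((s-t)/\varepsilon\bigr),\qquad Z=\E\chi(T),
$$
where $t$ is chosen to maximize $Z$. With a dot denoting the derivative, this choice gives
\begin{equation}\label{mode}
\sup_x\E\chi(T+x)=Z,\qquad\E\dot\chi(T)=0 .
\end{equation}
As $\varepsilon\to0$, we have $Z\to\max f$, and $t$ stays away from zero. Fix $\varepsilon$ so small that
$$
\max f\le2Z,\qquad t>\varepsilon,\qquad q_4(\tr D+2\varepsilon)<1 .
$$

Give $\zeta$ the density $\chi(T)/Z$ with respect to the standard Gaussian law, and let $\pi$ be the resulting law of $\theta$. We write $\Et$ for the expectation over this law of $\zeta$ and over the observations. The symbol $\E$ still refers to the Gaussian law of $\zeta$. By Lemma~\ref{le:bias} and \eqref{mode},
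\begin{equation}\label{cov}
\Et\,\zeta\zeta'\preceq I .
\end{equation}
Hence $\Et\theta\theta'\preceq M_0M_0'\preceq\Gamma$. Moreover $t-\varepsilon\le\Et T\le\tr D$, so $T\le\tr D+2\varepsilon$ on the support of $\chi(T)$. Thus $\pi$ is carried by the interior of $\Theta$.

\medskip\noindent{\bf Step 2: a van Trees inequality with tangent weights.}
Put $\Lambda=(I+M_0'JM_0)^{-1}$. Then $0\prec\Lambda\preceq I$, and $\Lambda$ is block diagonal with first block $I_4$. Define
$$
\partial=\Lambda^{1/2}\nabla_\zeta,\qquad u=\Lambda^{1/2}\zeta,\qquad v=\Lambda^{1/2}D\zeta,\qquad A=\Lambda^{1/2}D\Lambda^{1/2}.
$$
We have $0\prec A\preceq I$ and
$$
\partial_lu_i=\Lambda_{il},\qquad\partial_lv_i=A_{il},\qquad\partial T=2v .
$$
Gaussian integration by parts reads $\E[uF]=\E[\partial F]$. The function $\chi(T)$ has compact support away from $\zeta=0$, and $v\ne0$ there. All integrations by parts below therefore involve $C^1$ functions with compact support. Let
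$$
P=I-\frac{vv'}{|v|^2},\qquad\eta=v'u-\tr A,\qquad a=\frac{v'Av}{|v|^2},\qquad b=\frac{(\eta+2a)v-Av}{|v|^2}.
$$
Differentiating $P$ gives $\sum_l(P_{il}u_l-\partial_lP_{il})=u_i-b_i$. Since $P\,\partial T=0$, no derivative falls on $\chi$ when we integrate by parts along the rows of $P$. For every $C^1$ function $F$, we obtain
\begin{equation}\label{tangent}
\Et\bigl[(u-b)F\bigr]=\Et\bigl[P\,\partial F\bigr].
\end{equation}

Let $\wh\zeta$ be the posterior mean of $\zeta$, which is bounded. The Bayes estimator of $\theta$ is $M_0\wh\zeta$. Let $s$ be the score of the model with respect to $\zeta$. By regularity, $\E_\zeta s=0$, and $\zeta\mapsto\E_\zeta\wh\zeta$ is $C^1$ with Jacobian matrix $\E_\zeta[\wh\zeta s']$. By assumption,
$$
\Lambda^{1/2}\,\E_\zeta[ss']\,\Lambda^{1/2}\preceq(1+\delta)\,\Lambda^{1/2}M_0'JM_0\Lambda^{1/2}=(1+\delta)(I-\Lambda).
$$
Put $e=\Lambda^{-1/2}(\zeta-\wh\zeta)$ and $z=u-b-P\Lambda^{1/2}s$. Apply \eqref{tangent} to the coordinates of $\zeta-\E_\zeta\wh\zeta$. The terms containing the Jacobian cancel, leaving $\Et[ze']=\Et P$. From $\Et(e-z)(e-z)'\succeq0$ and $P(I-\Lambda)P\preceq I$ we deduce
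\begin{equation}\label{vt}
\Et\,ee'\succeq2\,\Et P-\Et\,zz'\succeq\mathcal M-\bar\delta I,
\end{equation}
where $\bar\delta=\int\delta\,d\pi$ and
$$
\mathcal M=\Et\bigl[2P-(u-b)(u-b)'-P(I-\Lambda)P\bigr].
$$

\medskip\noindent{\bf Step 3: an exact formula for $\tr\mathcal M$.}
By \eqref{tangent}, $\Et[(u-b)u']=\Et[P\Lambda]$. Hence
$$
\Et\,(u-b)(u-b)'=\Et\bigl[P\Lambda+\Lambda P-uu'+bb'\bigr].
$$
Substituting this in the definition of $\mathcal M$ gives
\begin{equation}\label{M}
\mathcal M=I-\Lambda+\Et\bigl[uu'-(I-P)(I-\Lambda)(I-P)-bb'\bigr].
\end{equation}
By \eqref{cov}, $\Et uu'\preceq\Lambda$. Therefore $\mathcal M\preceq I$. Taking traces in \eqref{M},
\begin{equation}\label{trM0}
\tr\mathcal M=d-1+\Et\Bigl[|u|^2-\tr\Lambda+\frac{v'\Lambda v}{|v|^2}-|b|^2\Bigr],
\end{equation}
and a direct expansion gives
$$
|b|^2=\frac{\eta^2+2a\eta}{|v|^2}+\frac{|Av|^2}{|v|^4}.
$$

Integration by parts along the field $v$ shows that
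$$
\E\bigl[(\eta F-v'\partial F)\,\chi(T)\bigr]=2\,\E\bigl[|v|^2F\,\dot\chi(T)\bigr].
$$
Take $F=\eta/|v|^2$. Since $\partial\eta=Au+\Lambda v$ and $\partial|v|^2=2Av$, this becomes
\begin{equation}\label{one}
\E\Bigl[\frac{\eta^2+2a\eta-v'Au-v'\Lambda v}{|v|^2}\,\chi(T)\Bigr]=2\,\E\bigl[\eta\,\dot\chi(T)\bigr].
\end{equation}
Integration by parts along the field $u$, together with $\E\dot\chi(T)=0$, gives
\begin{equation}\label{two}
\E\bigl[(|u|^2-\tr\Lambda)\,\chi(T)\bigr]=2\,\E\bigl[v'u\,\dot\chi(T)\bigr]=2\,\E\bigl[\eta\,\dot\chi(T)\bigr].
\end{equation}
The right-hand sides of \eqref{one} and \eqref{two} coincide. They cancel in \eqref{trM0}, and we are left with
\begin{equation}\label{trM}
\tr\mathcal M=d-1-\Et\,\frac{v'Au}{|v|^2}-\Et\,\frac{|Av|^2}{|v|^4}.
\end{equation}

\medskip\noindent{\bf Step 4: the two remaining terms.}
The first four coordinates of both $v$ and $Au=\Lambda^{1/2}D\Lambda\zeta$ equal $w$. Thus $|Av|^2/|v|^4\le|w|^{-2}$. For $x>0$ we have $p_4(x)/x=p_2(x)/2$ and $p_2=p_4+2\dot p_4$, while $p_4(0)=0$. By \eqref{mode},
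$$
\E\bigl[|w|^{-2}\chi(T)\bigr]=\tfrac12\,\E\bigl[\chi(T)-2\dot\chi(T)\bigr]=Z/2 .
$$
So the last expectation in \eqref{trM} is at most $1/2$.

For the other one, write $Au=(w,\tilde u)$. Then $v'Au\le|v|^2+|\tilde u|^2/4$. We have $|v|^2=\zeta'N\zeta$ with $N=D\Lambda D$, where $0\prec N\preceq I$ and $\tr N=4+m$ for some $m>0$. Also $|\tilde u|^2=\zeta'W\zeta$, where the only nonzero block of $W$ is the second block of $\Lambda N\Lambda$. Hence $\tr W\le m$.

For $\tau>0$ let $h\sim\mathcal N(0,\Sigma)$ with $\Sigma=(I+2\tau N)^{-1}$. Then $(1+2\tau)^{-1}I\preceq\Sigma\preceq I$. The ordered eigenvalues of $D^{1/2}\Sigma D^{1/2}$ are therefore at least those of $D/(1+2\tau)$. By Lemma~\ref{le:decomp}, $h'Dh$ has a density bounded by $(1+2\tau)\max f$. Since $1+2\tau x\ge(1+2\tau)^x$ on $[0,1]$, we also have $\det\Sigma\le(1+2\tau)^{-4-m}$. Lemma~\ref{le:bias} and $\int\chi=1$ now give
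$$
\E\bigl[|\tilde u|^2e^{-\tau|v|^2}\chi(T)\bigr]=(\det\Sigma)^{1/2}\,\E\bigl[h'Wh\,\chi(h'Dh)\bigr]
\le m\,(1+2\tau)^{-1-m/2}\max f .
$$
Integrating over $\tau>0$, we get $\Et[|\tilde u|^2/|v|^2]\le\max f/Z\le2$. So the first expectation in \eqref{trM} is at most $3/2$. We have proved that
\begin{equation}\label{three}
I-\mathcal M\succeq0,\qquad\tr(I-\mathcal M)\le3 .
\end{equation}

\medskip\noindent{\bf Step 5: the Bayes risk.}
The Bayes risk equals $\tr(G\,\Et ee')$ with $G=\Lambda^{1/2}M_0'HM_0\Lambda^{1/2}$. The eigenvalues of $G$ are $\tilde\kappa_i=\kappa_i(M_0M_0',J)$, because $K(M_0M_0',J)=M_0\Lambda M_0'$. Let $G_1\preceq G$ be obtained from $G$ by lowering its three largest eigenvalues to $\tilde\kappa_4$. By \eqref{vt} and \eqref{three},
$$
\tr(G\,\Et ee')\ge\tr(G_1\Et ee')\ge\tr G_1-3\tilde\kappa_4-\bar\delta\tr G_1
\ge\sum_{i\ge4}\tilde\kappa_i-\bar\delta\sum_{i\ge1}\tilde\kappa_i .
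$$
The matrix $M_0M_0'$ is the covariance of $\mathcal N(0,\Gamma)$ conditioned on a subspace of codimension four. Lemma~\ref{le:restrict} gives $\kappa_{i+4}(\Gamma,J)\le\tilde\kappa_i\le\kappa_i(\Gamma,J)$, and the theorem follows. \qed

\subsection{Proof of Theorem~\ref{th:linear}}

Given $X$, the model is regular with information $X'X$. The prior of Theorem~\ref{th:prior} does not depend on $X$. Hence $\cR^*\ge\E\sum_{i\ge8}\kappa_i(\Gamma,X'X)$ whenever $\Gamma\succ0$ and $\tr Q\Gamma<1$. Since $K(\Gamma,X'X)\preceq\Gamma$, the expectations of the $\kappa_i$ are continuous in $\Gamma$. This shows that $\Gamma_*$ exists and proves the lower bound.

For completeness we identify $\cR^L$. The risk of $A(X)Y$ at $\theta$ is $\ell(A,\theta\theta')$, where
$$
\ell(A,\Gamma)=\E\tr H\bigl[(I-AX)\Gamma(I-AX)'+AA'\bigr].
$$
This is affine in $\Gamma$. Its minimum in $A$ is $\Phi(\Gamma)=\E\tr HK(\Gamma,X'X)$, attained at $A_\Gamma=K(\Gamma,X'X)X'$. The matrix $\Gamma_*$ is a convex combination of matrices $\theta\theta'$ with $\theta\in\Theta$, so $\cR^L\ge\Phi(\Gamma_*)$. Conversely, for $\theta\in\Theta$ and $\Gamma_t=(1-t)\Gamma_*+t\theta\theta'$ with $0<t<1$,
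$$
\Phi(\Gamma_*)\ge\Phi(\Gamma_t)\ge(1-t)\Phi(\Gamma_*)+t\,\ell(A_{\Gamma_t},\theta\theta').
$$
Thus $\ell(A_{\Gamma_t},\theta\theta')\le\Phi(\Gamma_*)$. Letting $t\to0$, Fatou's lemma gives $\ell(A_{\Gamma_*},\theta\theta')\le\Phi(\Gamma_*)$. \qed

\subsection{Proof of Theorem~\ref{th:oracle}}\label{ss:oracle}

Put $z=\sqrt n(\wh\theta_{j,n})_j$, $\vartheta=\sqrt n(\theta_{j,n})_j$ and $\eta=z-\vartheta$. The vector $\eta$ is an orthogonal transform of $(\sigma_j\xi_j)_j$. Write $\varsigma=\varsigma_n(S)$. If $\Delta$ is diagonal with entries depending only on $\nu_j$, then $\E\,\eta'\Delta\eta=\varsigma\tr\Delta$.

We use the inequalities of Whittle, 1960. For $p\in\mathcal P_n$, any vector $h$ and any matrix $B$,
\begin{equation}\label{whittle}
\E(h'\xi)^4\le C|h|^4,\qquad\E(\xi'B\xi-\tr B)^4\le C(\tr BB')^2 .
\end{equation}
Since $\sum_j(S(x_j)-S(x_{j-1}))^2\le r/n$, they imply $\E(\wh\varsigma_n-\varsigma)^4\le Cn^{-2}$.

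Fix $\alpha_0=(\beta_0,l_0)$, and let $w_0$ be the unit mass at $\alpha_0$. Because $\wh w$ minimizes a quadratic function over a convex set,
$$
\Psi_n(w_0)\ge\Psi_n(\wh w)+\tfrac12\|\wh S_{\alpha_0}-\wh S_*\|_n^2 .
$$
For every function $F$ we also have
$$
\sum_\alpha\wh w_\alpha\|\wh S_\alpha-F\|_n^2=\sum_\alpha\wh w_\alpha\|\wh S_\alpha-\wh S_*\|_n^2+\|\wh S_*-F\|_n^2 .
$$
Use this with $F=y$ and with $F=\wh S_{\alpha_0}$, and put $\Delta_\alpha=\diag(\lambda_\alpha-\lambda_{\alpha_0})$. As in Bellec, 2018, we get
\begin{multline}\label{basic}
n\|\wh S_*-S\|_n^2\le n\|\wh S_{\alpha_0}-S\|_n^2+\beta_0^3\\
+\max_\alpha\Bigl(2\eta'\Delta_\alpha z-2\wh\varsigma_n\tr\Delta_\alpha-\tfrac12|\Delta_\alpha z|^2-\beta^3\Bigr).
\end{multline}
Let $d_\alpha^2=|\Delta_\alpha\vartheta|^2+\varsigma\tr\Delta_\alpha^2$. The expression under the maximum equals $Z_\alpha-d_\alpha^2/2-\beta^3$, where, with $B_\alpha=2\Delta_\alpha-\Delta_\alpha^2/2$,
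$$
Z_\alpha=\eta'(2\Delta_\alpha-\Delta_\alpha^2)\vartheta+(\eta'B_\alpha\eta-\varsigma\tr B_\alpha)-2(\wh\varsigma_n-\varsigma)\tr\Delta_\alpha .
$$
The entries of $\Delta_\alpha$ lie in $[-1,1]$, and $(\tr\Delta_\alpha)^2\le n\tr\Delta_\alpha^2$. So \eqref{whittle} gives $\E Z_\alpha^4\le Cd_\alpha^4$. Since $x-y\le x^4/y^3$ for $y>0$, the expectation of the maximum in \eqref{basic} is at most
\begin{equation}\label{sum}
C\sum_\alpha\frac{d_\alpha^4}{(d_\alpha^2+\beta^3)^3}\le C\sum_{\beta}\sum_l\frac1{\beta^3+|\lambda_{(\beta,l)}-\lambda_{\alpha_0}|^2}.
\end{equation}

It remains to show that the filters are well separated. For an integer $\omega\le n/2$ let $s_\omega=\sum_{\nu=1}^\omega(\nu/\omega)^\beta$ and
$$
\tau(\omega)=\sum_j\bigl(1-(\nu_j/\omega)^\beta\bigr)_+=1+2(\omega-s_\omega).
$$
We have $s_\omega\ge\max(1,\omega/(\beta+1))\ge(\omega+\beta)/(2\beta+1)$. Therefore
$$
\tau(\omega+1)-\tau(\omega)=2s_\omega\bigl(1-(1+1/\omega)^{-\beta}\bigr)\ge\frac{2\beta s_\omega}{\omega+\beta}\ge\frac23 .
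$$
For $l>m$, the vector $\lambda_{(\beta,l)}-\lambda_{(\beta,m)}$ has at most $2l^2$ nonzero entries, and their sum is at least $2(l^2-m^2)/3$. Its norm is thus at least $(l-m)/3$. If $l_\beta$ minimizes $|\lambda_{(\beta,l)}-\lambda_{\alpha_0}|$, it follows that $|\lambda_{(\beta,l)}-\lambda_{\alpha_0}|\ge|l-l_\beta|/6$ for all $l$. The inner sum in \eqref{sum} is then at most $C\beta^{-3/2}$, which is summable in $\beta$. \qed

\subsection{Proof of Theorem~\ref{th:sharp}}

The upper bound in \eqref{gap} is a case of Proposition~\ref{pr:design}. For the rest we keep the notation $z=\vartheta+\eta$, where $\eta$ is now standard Gaussian, and we multiply all risks by $n$.

Put $b_j=\mu\sqrt{a_{j,n}}$, where $\mu>0$ solves $\tau:=\sum_jb_j(1-b_j)_+=\mu^2nr$. The ellipsoid \eqref{alias} becomes $\sum b_j^2\vartheta_j^2\le\tau$. Let $p_j=\min(b_j,1)$. By Pinsker's formula,
$$
\cR:=n\cR^L_n(r)=\tau+\sum_j(1-p_j)^2 .
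$$
This is the maximal risk of the estimator $((1-p_j)z_j)_j$. It is also the Bayes risk for independent centered Gaussian $\vartheta_j$ with variances $(1/b_j-1)_+$. Let $\mathcal J=\{j:b_j<2\}$ and let $N$ be its cardinality. From $a_{j,n}\asymp(1+\nu_j)^{2k}$ we get
\begin{equation}\label{sizes}
N\asymp n^{1/(2k+1)},\qquad cN\le\sum_jp_j^2(1-p_j)^2\le\tau\le N/4 .
\end{equation}

\medskip\noindent{\bf The lower bound in \eqref{gap}.}
For a sequence $\varphi$ with $|\varphi_j|\le1$, set
$$
V_\varphi=\sum_{j\in\mathcal J}\varphi_jp_j(p_jz_j^2-1),\qquad m_\varphi=\E V_\varphi,\qquad
h^\varphi_j=\frac{\varphi_jp_jz_jV_\varphi}N\,\mathbf 1_{j\in\mathcal J}.
$$
On the ellipsoid, $|m_\varphi|\le2\tau\le N$ and $\E V_\varphi^2\le m_\varphi^2+CN$. The Cauchy--Schwarz inequality and the equivalence of moments of Gaussian polynomials give
$$
\E|h^\varphi|^2\le C(1+m_\varphi^2/N).
$$
For the constant sequence $\varphi=1$ we have $m_1=\sum_{\mathcal J}p_j^2\vartheta_j^2-\tau\le0$, and the constraint gives $\sum_{j\notin\mathcal J}\vartheta_j^2\le|m_1|/4$. The linear estimator therefore has risk at most $\cR-3|m_1|/4$.

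By Stein's identity, adding $h(z)$ to this estimator changes its risk by $2\ell(h)+\E|h|^2$, where $\ell(h)=\E[\operatorname{div}h-\sum_jp_jz_jh_j]$. Put $\psi_j=2p_j^2-p_j$. Since $\operatorname{Var}z_j^2=4\vartheta_j^2+2$, we find
$$
N\ell(h^\varphi)=\E\Bigl[2\sum_{\mathcal J}\varphi_j^2p_j^3z_j^2-V_\varphi^2\Bigr]
=-m_\varphi^2-2m_{\varphi^2\psi}+2\sum_{\mathcal J}\varphi_j^2p_j^2(1-p_j)^2 .
$$
Take $h=-\varepsilon h^1+\varepsilon^{3/2}h^\psi$. For small $\varepsilon$, by \eqref{sizes}, the risk of the modified estimator is at most
$$
\cR-\frac34|m_1|+\frac{C\varepsilon m_1^2}N-c\varepsilon+C\varepsilon^{3/2}+\frac{4\varepsilon m_\psi-\varepsilon^{3/2}m_\psi^2}N .
$$
Here $m_1^2/N\le|m_1|$, and the last fraction is at most $4\sqrt\varepsilon/N$. For a small fixed $\varepsilon$ and large $n$, the risk is thus at most $\cR-c\varepsilon/2$ on the whole ellipsoid.

\medskip\noindent{\bf The bound \eqref{price}.}
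Since $\cR_n^*\le\cR_n^L$, it suffices to prove \eqref{price} with $\cR^L_n(\rho)$ in place of $\cR_n^*(\rho)$. Fix an estimator, and let $\Delta/n$ be the resulting supremum over $\rho$. We may assume that the estimator takes its values in the ellipsoid of radius $2r$, because projection onto it does not increase these risks.

Let $T\in[\tau/2,2\tau]$ and $|t|\le1/2$. On the ellipsoid $\sum b_j^2\vartheta_j^2\le T$, the filter $(1-(1+t)b_j)_+$ has risk at most
$$
(1+t)^2T+\sum_j\bigl(1-(1+t)b_j\bigr)_+^2\le\cR+(1+2t)(T-\tau)+t^2(T+4N).
$$
Choosing $t=-(T-\tau)/(T+4N)$ gives
$$
n\cR^L_n(rT/\tau)\le\cR+(T-\tau)-\frac{(T-\tau)^2}{5N}.
$$
Now draw $\vartheta$ from the Gaussian prior above and put $T=\sum b_j^2\vartheta_j^2$. This variable has mean $\tau$ and variance $2\sum p_j^2(1-p_j)^2\ge cN$. It leaves $[\tau/2,2\tau]$ with probability at most $2e^{-cN}$. The second moment of the loss is polynomial in $n$, so this event contributes $o(1)$ to the Bayes risk, uniformly in the estimator. As the Bayes risk is at least $\cR$, we obtain
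$$
\cR\le\cR+\Delta\,\mathbf P(\tau/2\le T\le2\tau)-\frac{\operatorname{Var}T}{5N}+o(1).
$$
Hence $\Delta\ge c$ for large $n$. \qed

\section*{References}
\begingroup\small\parindent0pt\parskip3pt

Allard, T. (2025). Metric entropy and minimax risk of ellipsoids with an application to Pinsker's theorem. arXiv:2510.22441.

Belitser, E., Levit, B. (1995). On minimax filtering over ellipsoids. {\em Math. Methods Statist.} 4, 259--273.

Bellec, P. C. (2018). Optimal bounds for aggregation of affine estimators. {\em Ann. Statist.} 46, 30--59.

Bellec, P. C., Yang, D. (2019). The cost-free nature of optimally tuning Tikhonov regularizers and other ordered smoothers. arXiv:1905.12517.

Dai, D., Rigollet, P., Zhang, T. (2012). Deviation optimal learning using greedy $Q$-aggregation. {\em Ann. Statist.} 40, 1878--1905.

Dicker, L. H. (2016). Ridge regression and asymptotic minimax estimation over spheres of growing dimension. {\em Bernoulli} 22, 1--37.

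Donoho, D. L., Liu, R. C., MacGibbon, B. (1990). Minimax risk over hyperrectangles, and implications. {\em Ann. Statist.} 18, 1416--1437.

Efromovich, S., Pinsker, M. (1996). Sharp-optimal and adaptive estimation for heteroscedastic nonparametric regression. {\em Statist. Sinica} 6, 925--942.

Galtchouk, L., Pergamenshchikov, S. (2010). Adaptive asymptotically efficient estimation in heteroscedastic nonparametric regression. arXiv preprint, February 2010.

Gill, R. D., Levit, B. Y. (1995). Applications of the van Trees inequality: a Bayesian Cram\'er--Rao bound. {\em Bernoulli} 1, 59--79.

Juditsky, A., Nemirovski, A. (2018). Near-optimality of linear recovery in Gaussian observation scheme under $\|\cdot\|_2^2$-loss. {\em Ann. Statist.} 46, 1603--1629.

Marchand, E. (1993). Estimation of a multivariate mean with constraints on the norm. {\em Canad. J. Statist.} 21, 359--366.

Nussbaum, M. (1985). Spline smoothing in regression models and asymptotic efficiency in $L_2$. {\em Ann. Statist.} 13, 984--997.

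Pathak, R., Wainwright, M. J., Xiao, L. (2023). Noisy recovery from random linear observations: sharp minimax rates under elliptical constraints. arXiv:2303.12613.

Pinsker, M. S. (1980). Optimal filtering of square integrable signals in Gaussian white noise. {\em Problems Inform. Transmission} 16, 120--133.

Whittle, P. (1960). Bounds for the moments of linear and quadratic forms in independent variables. {\em Theory Probab. Appl.} 5, 302--305.
\par\endgroup

\end{document}
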